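# The Golden Ratio Threshold for Fully Dynamic $k$-Center Clustering with Recourse

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the best approximation ratio for fully dynamic $k$-center that is compatible with near-optimal update time and recourse. An oblivious adversary inserts and deletes points of a metric space, and we maintain at most $k$ centers, whose covering radius is compared with that of the best $k$ points of the space. The answer is $1+\sqrt5\approx3.236$. We give a $(1+\sqrt5+\epsilon)$-approximation with $\tilde O(k/\epsilon)$ amortized update time and $\tilde O(1/\epsilon)$ amortized recourse. The best previous ratio in this regime was $20$, obtained with constant recourse by Bhattacharya et al. [ICML'25]. We also prove unconditionally that every algorithm with a ratio below $1+\sqrt5$ has amortized recourse $\Omega(k)$ or makes $\Omega(n/k^2)$ distance queries per update.

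## 1 Introduction

In the *$k$-center* problem we are given a set $V$ of points in a metric space $(\mathcal X,d)$. We must choose a set $S$ of at most $k$ *centers* so as to minimize $\mathrm{cl}(S):=\max_{x\in V}d(x,S)$. Following the formulation of Bateni et al. [BEJM21], we write
$$\mathrm{OPT}_k:=\min_{S\subseteq\mathcal X,\ |S|\le k}\mathrm{cl}(S).$$
In the static setting, a $2$-approximation can be computed greedily [Gon85, HS86], and any smaller constant is NP-hard [HN79].

**The dynamic setting:** Here $V$ changes through point insertions and deletions, and never holds more than $n$ points. An algorithm is judged by its *approximation ratio*, its *update time*, and its *recourse*, which is the number of points that enter or leave $S$ per update. The update time must be $\tilde\Omega(k)$ [BEJM21] and the recourse must be $\Omega(1)$. We therefore call $\tilde O(k)$ update time and $\tilde O(1)$ recourse *near-optimal*. The tilde hides polylogarithmic factors in $n$ and in the aspect ratio $\Delta$.

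**The state-of-the-art for dynamic $k$-center:** When recourse is ignored, dynamic algorithms essentially match the static ratio. Chan, Guerquin and Sozio [CGS18] obtained ratio $2+\epsilon$ with update time $\tilde O(k^2/\epsilon)$, and Bateni et al. [BEJM21, BEF+23] reduced the time to $\tilde O(k/\epsilon)$. When polynomial update time is allowed, a constant ratio is possible with constant worst-case recourse [LHG+24, FS25].

The first algorithm with near-optimal update time and recourse had ratio $O(\log n\log k)$ [BCG+24]. Bhattacharya, Costa, Farokhnejad, Lattanzi and Parotsidis [BCF+25], whose paper is our starting point, obtained ratio $20$ with constant amortized recourse, and asked for a better ratio. Grilnberger and Skarlatos [GS26] have since obtained a constant ratio with worst-case guarantees against an adaptive adversary. These results leave open whether a fast and stable algorithm can be as accurate as a static one.

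> **Q: What is the best approximation ratio achievable with near-optimal update time and near-optimal recourse?**

**Our contribution:** We find this ratio exactly, and it is larger than $2$.

**Theorem 1.1 (informal).** *For fully dynamic $k$-center with $\tilde O(k)$ update time and $\tilde O(1)$ recourse, every constant ratio above $1+\sqrt5$ is achievable, and no ratio below $1+\sqrt5$ is.*

Two points delimit the result.

- Our recourse is polylogarithmic, whereas that of [BCF+25] is constant.
- Several papers, including [BCF+25], require the centers to lie in $V$, both for the algorithm and for the optimum. Our algorithm only opens points of $V$, so its guarantee also holds in that formulation. The lower bound uses optimal centers outside $V$, and we do not claim it for that formulation.

**Related work:** The study of low-recourse clustering was initiated by Lattanzi and Vassilvitskii [LV17]. For $k$-median, see [FLNS21, BCF25, Fan26]. Our algorithm rests on a dichotomy: two good solutions are close, or many centers can be removed cheaply. Dichotomies of this kind are used for $k$-median in [FLNS21, BCF25]. Trading updates against extra centers is also a familiar idea, as in the lazy-updates lemma of [BCG+24]. The golden ratio arises from balancing two scales in a warm-up lower bound of Kozma [Koz26], which concerns the different problem of choosing nested solutions for all $k$.

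### 1.1 Technical Overview

Let $\varphi=(1+\sqrt5)/2$, so that $1+1/\varphi=\varphi$.

**The algorithm of [BEJM21]:** For geometrically increasing thresholds $\lambda_t$, this algorithm maintains a random greedy maximal independent set $N_t$ of the graph that joins points at distance at most $\lambda_t$. It outputs the first $N_t$ with at most $k$ points. Each $N_t$ is stable. However, $N_t$ and $N_{t+1}$ may be almost disjoint, and a single update can cause a switch between them.

**Obtaining good recourse:** We postpone switches in both directions. Put $r=\lambda_t/\varphi$.

- While $\mathrm{OPT}_k>r/2$, the cost of $N_t$ is at most $2\varphi\cdot\mathrm{OPT}_k$, so we need not move down.
- If $N_t$ has $k+j$ points, with $j\geq 1$, we try to remove $j$ of them by local moves. It suffices to serve an $r$-net within distance about $\lambda_t$. The cost is then about $\lambda_t+r=\varphi\lambda_t$, while $\mathrm{OPT}_k>\lambda_t/2$.

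Suppose that $V$ can be split into $k+J$, and no fewer, sets of diameter at most $r$. Our main lemma says that if there are too few local moves, then $N_t$ and $N_{t+1}$ differ in $O(J\log n)$ points. We can then afford to move up, because the bound $\mathrm{OPT}_k>r/2$ stays true for $J$ updates.

**Finding the local moves:** The natural choice of $r$-net is the greedy one, computed in the same random order as $N_t$ and $N_{t+1}$. This works unless many points of these two sets crowd around a few points of the $r$-net. In that case we let the crowded points replace parts of the net, and cover whatever is left over by a second, independent net. We do this separately for each dyadic range of the random order, which keeps the update time near-linear in $k$.

**Theorem 1.2.** *For every $\epsilon\in(0,1)$, there is an algorithm for dynamic $k$-center that always maintains a set $S\subseteq V$ with $|S|\le k$ and $\mathrm{cl}(S)\le(1+\sqrt5+\epsilon)\,\mathrm{OPT}_k$. Against an oblivious adversary, its expected amortized update time is $\tilde O(k/\epsilon)$ and its expected amortized recourse is $\tilde O(1/\epsilon)$.*

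**The lower bound:** We combine a large permanent point set with a small temporary grid, and toggle between two states. In one state, every good solution consists almost entirely of grid points. In the other, one permanent point is far from the whole grid. A fast algorithm cannot locate this point, so it has to open many centers outside the grid.

**Theorem 1.3.** *Let $k\ge100$, $n\ge2k^2$ and $\alpha<1+\sqrt5$. Consider a randomized algorithm that accesses $(\mathcal X,d)$ through distance queries and maintains at most $k$ centers in $\mathcal X$. Suppose that, on every fixed input and after each update, its solution is $\alpha$-approximate with probability at least $2/3$. Then on some fixed input it has expected amortized recourse $\Omega(k)$, or makes $\Omega(n/k^2)$ expected amortized queries per update. This holds even if $\Delta<3$ and $|\mathcal X|=n^{O(1)}$.*

For example, when $k=n^{1/10}$, beating $1+\sqrt5$ requires update time $\Omega(k^8)$, or recourse within a constant factor of replacing every center after every update.

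### 1.2 Preliminaries and Notations

The set $V$ is initially empty, and $T$ denotes the number of updates. We assume that $k<n$, that distinct inserted points are at distance in $[1,\Delta]$, and that $n$ and $\Delta$ are known. A distance query takes constant time. Our algorithm treats a reinserted point as a new point. We write $\oplus$ for symmetric difference, and logarithms are in base $2$.

**Definition 1.4 (Cell Number).** The *cell number* $\theta(\lambda)$ is the least number of sets of diameter at most $\lambda$, called *cells*, that partition $V$. A set is *$\lambda$-separated* if all its pairwise distances exceed $\lambda$.

The following properties are immediate.

**Fact 1.5.**

1. *If $\theta(\lambda)>k$, then $\mathrm{OPT}_k>\lambda/2$.*
2. *A $\lambda$-separated subset of $V$ has at most one point in each cell, and hence at most $\theta(\lambda)$ points.*
3. *The number $\theta(\lambda)$ is non-increasing in $\lambda$, and an update changes it by at most $1$.*

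## 2 Our Dynamic Algorithm (Theorem 1.2)

We first state the guarantees of two components. We then give the algorithm and analyze it.

### 2.1 Random Greedy Nets

Each point receives an independent uniform *rank* in $(0,1)$ when it is inserted. Points of smaller rank are *earlier*. The *greedy $\lambda$-net* $N$ is obtained by scanning $V$ in order of rank, and keeping each point that has no kept point within distance $\lambda$. It is $\lambda$-separated and satisfies $\mathrm{cl}(N)\le\lambda$.

The *parent* $p_N(x)$ of a point $x\in V$ is the earliest point of $N$ within distance $\lambda$ of $x$. (It is called the eliminator in [BDH+19].) If $x\in N$ then $p_N(x)=x$. Otherwise $p_N(x)$ is strictly earlier than $x$.

**Lemma 2.1.** *Fix $\lambda$ and an update sequence that is independent of the ranks.*

1. [BEJM21] *The first $\min\{2k+1,|N|\}$ points of $N$ can be maintained in $O(k\log n+\log^2n)$ expected amortized time.*
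2. [CHK16, Theorem 1] *Each update changes at most one point of $N$ in expectation.*
3. [BDH+19] *For any fixed time and $\rho\in(0,1)$, the following holds with probability at least $1-n^{-10}$. Among the points whose parent has rank greater than $\rho$, each has $O(\rho^{-1}\log n)$ others within distance $\lambda$.*

Let $h=\lceil2/\epsilon\rceil$ and $\lambda_i=\varphi^{(i-1)/h}$. Let $L=O(\epsilon^{-1}\log(2\Delta))$ be the first index with $\lambda_L\ge\Delta$. For $-h\le i\le L+1$, let $N_i$ be the greedy $\lambda_i$-net. **All these nets use the same ranks.** Note that $N_0=V$, $|N_L|\le1$ and $\lambda_{t-h}=\lambda_t/\varphi$. We define the *excess* of $N_t$ to be
$$j_t:=\max\{0,|N_t|-k\}.$$

### 2.2 The Guarantees of `Compressor`

A *move* at scale $t$ either removes one point of $N_t$, or removes two points of $N_t$ and adds one point of $V$. A *pool* is a family of moves whose removed points are all distinct. To *apply* a set of moves, we start from $N_t$, perform all their removals, and then perform all their additions. Applying $j_t$ moves of one pool gives a set $S\subseteq V$ with
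$$|S|\le k\qquad\text{and}\qquad|S\oplus N_t|\le3j_t.\tag{1}$$

We prove the following lemma in Section 3.

**Lemma 2.2.** *For each $t\in\{0,\dots,L\}$, there is a data structure `Compressor`$(t)$ that stores $O(\log n)$ pools. After an update it may report* overflow, *in which case $\theta(\lambda_{t-h})>2k$. Otherwise $|N_t|,|N_{t+1}|\le2k$, and the following hold.*

- **(a)** *Applying any subset of one pool gives a set of cost at most $\lambda_{t+1}+\lambda_{t-h}$.*
- **(b)** *If $j_t\ge1$ and every pool has fewer than $2j_t$ moves, then, for an absolute constant $c_0\ge4$,*
$$|N_t\oplus N_{t+1}|\le c_0\,\big(\theta(\lambda_{t-h})-k\big)\log n.$$

*Moreover:*

- **(c)** *Over $T$ updates, in expectation, the data structure takes $\tilde O(kT)$ time and deletes $\tilde O(T)$ moves from its pools.*

### 2.3 Our Algorithm: `Golden-k-Center`

We maintain the first $2k+1$ points of every net, and run `Compressor`$(t)$ for every $t$. Each scale $i\in\{0,\dots,L\}$ has a deadline $D_i$, initially $0$. Scale $i$ is *blocked* during update $s$ if $s<D_i$. After the data structures have processed update $s$, we proceed as follows.

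1. Let $t$ be the smallest unblocked scale.
2. If $j_t=0$, output $N_t$ and stop.
3. If `Compressor`$(t)$ reports overflow, set $\tau=k$ and go to Step 7.
4. If the previous output used a pool of scale $t$ that still has at least $j_t$ moves, keep using that pool. Apply $j_t$ of its moves, retaining as many previously applied moves as possible. Output the result and stop.
5. If some pool of scale $t$ has at least $2j_t$ moves, *select* it. Apply $j_t$ of its moves, output the result and stop.
6. Set $\tau=\max\big\{j_t,\ \lceil|N_t\oplus N_{t+1}|/(c_0\log n)\rceil\big\}$.
7. Scale $t$ *fails*. Set $D_i\leftarrow\max\{D_i,s+\tau\}$ for all $i\le t$, and return to Step 1.

We always have $1\le\tau\le k$. The blocked scales always form a prefix of $\{0,\dots,L\}$. Since $j_L=0$, scale $L$ never fails, and the loop terminates.

### 2.4 Analysis of Our Algorithm

**Approximation ratio:** A blocked scale certifies a lower bound on the optimum.

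**Lemma 2.3.** *Whenever scale $i$ is blocked, $\theta(\lambda_{i-h})>k$.*

*Proof.* Suppose that scale $t$ fails during update $s$. Then $\theta(\lambda_{t-h})\ge k+\tau$. In Step 3 this follows from the overflow guarantee. In Step 6 it follows from Lemma 2.2(b) and from $\theta(\lambda_{t-h})\ge|N_t|=k+j_t$. By Fact 1.5(3), we have $\theta(\lambda_{i-h})>k$ for all $i\le t$ during updates $s,\dots,s+\tau-1$. ∎

Let $t$ be the scale that produces the output $S$.

- If $j_t=0$ and $t=0$, then $S=V$.
- If $j_t=0$ and $t>0$, then $\mathrm{cl}(S)\le\lambda_t$. Scale $t-1$ is blocked, so $\mathrm{OPT}_k>\lambda_{t-1-h}/2$.
- If $j_t>0$, then $\mathrm{OPT}_k>\lambda_t/2$. Lemma 2.2(a) gives $\mathrm{cl}(S)\le(\varphi^{1/h}+\varphi^{-1})\lambda_t\le\varphi^{1+1/h}\lambda_t$.

In every case the ratio is at most
$$2\varphi^{1+1/h}\le2\varphi\Big(1+\frac{\varphi-1}{h}\Big)=2\varphi+\frac2h\le1+\sqrt5+\epsilon.$$

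**Recourse:** Let $B$ be the total number of changes to the full nets $N_i$, plus the total number of moves deleted from pools. By Lemmas 2.1(2) and 2.2(c), $\mathbb E[B]=\tilde O(T/\epsilon)$.

**Lemma 2.4.** *The updates that leave the output scale unchanged have total recourse $O(B)$.*

*Proof.* Consider such an update, with output scale $t$. If $j_t=0$ before or after it, then both values of $j_t$ are at most the number of changes to $N_t$. By (1), the recourse is proportional to this number. If the update ends in Step 4, the recourse is proportional to the changes to $N_t$ plus the deletions from the pool in use.

Otherwise we abandon one pool and select another. When the abandoned pool was selected, the excess had some value $j$, and the pool had at least $2j$ moves. Suppose that since then $N_t$ has had $b_1$ changes and the pool has lost $b_2$ moves. Step 4 did not apply, so
$$2j-b_2<j_t\le j+b_1.$$
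Thus $j<b_1+b_2$, and by (1) the recourse is $O(b_1+b_2)$. The time intervals charged by different abandonments are disjoint. ∎

**Lemma 2.5.** *The updates that change the output scale have total recourse $O(B+LT\log n)$.*

*Proof.* Define $\kappa_i:=\min\{k,\ j_i+|N_i\oplus N_{i+1}|\}$. We charge scale $i$ the current value of $\kappa_i$ each time it becomes blocked or unblocked.

Scale $i$ becomes blocked only when it fails itself. At that moment $\kappa_i=O(\tau\log n)$, by the choice of $\tau$. The intervals $[s,s+\tau)$ belonging to the failures of scale $i$ are disjoint and lie in $[1,T+k]$. A failure requires $|V|>k$, and hence $T>k$. So the charges for blocking scale $i$ sum to $O(T\log n)$.

The charge for unblocking scale $i$ is at most the preceding charge for blocking it, plus twice the number of intervening changes to $N_i$ and $N_{i+1}$. Hence all charges together sum to $O(B+LT\log n)$.

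Now suppose that an update changes the output scale from $t'$ to $t$. Every scale $i$ with $\min\{t,t'\}\le i<\max\{t,t'\}$ is charged during this update. If one of these charges equals $k$, it pays for the recourse, which is at most $2k$. Otherwise the sum of the charges bounds each of $j_t$, $j_{t'}$ and $|N_t\oplus N_{t'}|$, evaluated after the update. By (1), the recourse is at most a constant times this sum plus the number of changes to $N_{t'}$. ∎

The expected amortized recourse is therefore $\tilde O(1/\epsilon)$.

**Update time:** There are $\tilde O(1/\epsilon)$ nets and compressors, each with $\tilde O(k)$ expected amortized update time. Steps 1–7 run at most once per scale in an update, and each run takes $\tilde O(k)$ time. (The deadline increases of an update can be propagated downward in one final pass.) This proves Theorem 1.2, given Lemma 2.2.

## 3 The Algorithm `Compressor` (Proof of Lemma 2.2)

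Fix a scale $t$, and write
$$r=\lambda_{t-h},\qquad\lambda=\lambda_{t+1},\qquad A=N_{t-h},\qquad C=N_t,\qquad D=N_{t+1}.$$
We call the points of $A$ *landmarks*. All three nets are $r$-separated, and every point is within $\lambda$ of each of its three parents.

Let $Q=\lceil\log n\rceil$. The *level* $\ell(x)$ of a point is the largest $q\in\{0,\dots,Q\}$ such that its rank is at most $2^{-q}$.

### 3.1 Description of the Data Structure

If one of $A,C,D$ has more than $2k$ points, the data structure records the update, reports overflow, and does nothing else. Otherwise it *synchronizes*, which means that it brings all the objects below up to date.

**Systems:** A *system* consists of a set $W\subseteq V$ of *demands* and a set $K\subseteq C$ of *candidates*. Each system supplies one pool. The *plain system* has $W=A$ and $K=C$.

There is also a *refined system* for each $N\in\{C,D\}$ and each $q\in\{0,\dots,Q\}$. It is defined in three steps.

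1. Consider the bipartite graph that joins $g\in N$ to $z\in A$ when $\ell(z)=q$, the point $g$ is strictly earlier than $z$, and $d(g,z)\le r$. Maintain a maximal matching $M$ of this graph. For a pair $(g,z)\in M$, we call $g$ a *leaf*. The pair *covers* the points that are within $r$ of both $g$ and $z$.
2. Let $E$ be the set of points $x\in V$ such that $p_A(x)$ is matched and no pair of $M$ covers $x$. Give each point a **fresh independent rank** whenever it enters $E$. Let $X$ consist of the first $2k+1$ points of the greedy $r$-net of $E$ under these ranks. The fresh ranks are used for nothing else.
3. Set
$$W=\{\text{unmatched landmarks}\}\cup\{\text{leaves}\}\cup X,\qquad K=\{p_C(z):(g,z)\in M\}.$$

We also report overflow if some set $X$ has $2k+1$ points. Every overflow exhibits an $r$-separated set of more than $2k$ points, so it implies $\theta(r)>2k$.

**Guards:** In each system, every point of $C\setminus K$ is either a *guard* or *waiting*. A point that enters $C\setminus K$ starts out waiting. A demand is *exposed* if there is no guard within distance $\lambda$ of it.

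Let $u$ be the number of waiting points and $e$ the number of exposed demands. If $u>e/15$ once the sets above have been updated, we *promote* all waiting points to guards. Thus every synchronization ends with
$$u\le e/15.\tag{2}$$
The delay prevents one frequently changing point from repeatedly changing the status of many demands.

**Moves:** The *burden* of a candidate $c$ is the set of exposed demands $w$ with $p_C(w)=c$. Burdens are pairwise disjoint. We allow three types of moves.

- **(M0)** Remove a candidate whose burden is empty.
- **(M1)** Take two candidates with burdens $\{w\}$ and $\{w'\}$, where $w$ and $w'$ have the same parent $y$ in $A$, or the same parent $y$ in $D$. Replace the two candidates by $y$.
- **(M2)** Take two candidates with burdens $\{w\}$ and $\{w'\}$, and a point $y\in C\cup D$ within $\lambda$ of both $w$ and $w'$. Replace the two candidates by $y$. This move *reserves* $y$.

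The pool of the system is an inclusion-maximal family of such moves in which no candidate is removed twice and no point is reserved twice.

### 3.2 Cost Analysis

We prove Lemma 2.2(a). Assume that there is no overflow.

First, every $x\in V$ is within $r$ of a demand. This is clear in the plain system. In a refined system, either $p_A(x)$ is unmatched, or $x$ is covered by a pair and hence is within $r$ of a leaf, or $x\in E$ and hence is within $r$ of $X$.

Second, after applying any subset of the pool, every demand $w$ is within $\lambda$ of a center. If $w$ is not exposed, a guard serves it, and guards are never removed. If $p_C(w)$ is not removed, it serves $w$. In the remaining case, $w$ is in the burden of a removed candidate, and the point added by that move serves it.

The cost is therefore at most $\lambda+r$. ∎

### 3.3 Small Pools Imply Close Nets

We prove Lemma 2.2(b). Assume that there is no overflow, that $j:=|C|-k\ge1$, and that every pool has fewer than $2j$ moves.

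Put $J:=\theta(r)-k\ge j$, and fix a partition of $V$ into $k+J$ cells of diameter at most $r$. The partition is used only in the analysis. Each of $A$, $C$, $D$ and each set $X$ has at most one point per cell.

We begin with the plain system. It has no guards, so every landmark is in the burden of its parent in $C$. Call a landmark *single* if it is the only member of that burden and its parent is not removed by any move of the plain pool. Call a cell *regular* if it contains a single landmark and no point reserved by the plain pool.

**Claim 3.1.** *We have $|A|\ge k-J$. At most $8J$ landmarks are not single, and at most $12J$ cells are not regular.*

*Proof.* By maximality, every candidate with an empty burden gives a move of the pool. Hence more than $|C|-2j\ge k-J$ burdens are nonempty, and $|A|\ge k-J$.

Since $|A|\le k+J$, the burdens of size at least two contain at most $4J$ landmarks in total. The moves of the pool involve at most $4J$ further landmarks.

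Finally, at most $2J$ cells contain no landmark, at most $8J$ contain a landmark that is not single, and at most $2J$ contain a reserved point. ∎

**Claim 3.2.** *If $y\in C\cup D$ lies in a regular cell, then the landmark of that cell is the only single landmark within $\lambda$ of $y$.*

*Proof.* The landmark of the cell is single and is within $r\le\lambda$ of $y$. The point $y$ is not reserved. A second such landmark would let us add a move of type (M2) to the plain pool. ∎

The next two claims bound the sizes of the matchings from below and from above.

**Claim 3.3.** *For each $N\in\{C,D\}$, the matchings of the $Q+1$ refined systems for $N$ have total size at least $(|A\setminus N|-20J)/2$.*

*Proof.* Distinct single landmarks have distinct parents in $N$. For $N=C$ this holds by definition. For $N=D$ it holds because no move of type (M1) can be added to the plain pool.

By Claim 3.1, all but $20J$ landmarks $z\in A\setminus N$ are therefore single and have their parent $g=p_N(z)$ in a regular cell. By Claim 3.2, such a landmark lies in the same cell as $g$, so $d(g,z)\le r$. Also $g$ is strictly earlier than $z$, because $z\notin N$. Hence $(g,z)$ is an edge of the graph for level $\ell(z)$.

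These edges are vertex-disjoint. A maximal matching has at least half the size of any matching in the same graph, and the claim follows. ∎

**Claim 3.4.** *In every refined system, $|M|=O(J)$.*

*Proof.* Call a pair $(g,z)\in M$, and its leaf $g$, *good* if $z$ is single and both $g$ and $p_C(z)$ lie in regular cells. Leaves are distinct points of $N$, and single landmarks have distinct parents in $C$. So by Claim 3.1, at most $32J$ pairs are not good.

Let $(g,z)$ be good. By Claim 3.2, the points $g$, $z$ and $p_C(z)$ lie in one cell $R$. We make two observations.

- **(i) The only demand in $R$ is $g$.** The only landmark in $R$ is $z$, which is matched. The only point of $N$ in $R$ is $g$. The pair $(g,z)$ covers all of $R$, so $R$ contains no point of $E$, and hence none of $X$.
- **(ii) The landmark $p_A(g)$ is not single.** It is no later than $g$, so it is strictly earlier than $z$. It is also within $r$ of $g$. Now apply Claim 3.2 to $g$.

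Let $\nu$ be the number of exposed demands that are not good leaves. Each lies in a cell without a guard, and by (i) this is not the cell of a good pair. Such a cell has no point of $C$, or has a waiting point, or has a candidate that comes from a pair that is not good. There are at most $J+u+32J$ such cells, and each contains at most three demands. Using (2) and $e\le|M|+\nu$, we get
$$\nu\le3u+O(J)\le\frac{|M|+\nu}{5}+O(J),\qquad\text{and so}\qquad\nu\le\frac{|M|}4+O(J).$$

The good pairs give at least $|M|-32J$ distinct candidates. Discard the following ones:

- those with an empty burden (fewer than $2j$, by maximality of this system's pool);
- those whose burden contains a demand that is not a good leaf (at most $\nu$);
- those whose burden contains two or more good leaves (at most $|M|/2$);
- those removed by a move of this system's pool (fewer than $4j$).

At least $|M|/4-O(J)$ candidates remain, and the burden of each is one good leaf. These leaves have distinct parents in $A$, since otherwise a move of type (M1) could be added to the pool. By (ii) and Claim 3.1, there are at most $8J$ such parents. Thus $|M|/4-O(J)\le8J$. ∎

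Claims 3.3 and 3.4 give $|A\setminus N|=O(J\log n)$ for both $N\in\{C,D\}$. Since $|N|\le k+J$ and $|A|\ge k-J$, we also have $|N\setminus A|\le|A\setminus N|+2J$. Therefore
$$|C\oplus D|\le|A\oplus C|+|A\oplus D|=O(J\log n).$$
This proves Lemma 2.2(b). ∎

### 3.4 Recourse and Update Time Analysis

We prove Lemma 2.2(c). A *batch* is the sequence of updates between two consecutive synchronizations. We use the superscripts "old" and "new" for the states at its two ends. At both ends, $A$, $C$ and $D$ have at most $2k$ points each. The *weight* of the batch is
$$\omega:=(\text{number of its updates})+\sum_{N\in\{A,C,D\}}\ \sum_{z\in N^{\rm old}\oplus N^{\rm new}}2^{\ell(z)}.$$

**Lemma 3.5.** *The expected total weight of all batches is $O(T\log n)$.*

*Proof.* Fix a net, an update and a level $q$. The net points of rank at most $2^{-q}$ form the greedy net of the points of $V$ with rank at most $2^{-q}$. The update affects this subset of $V$ with probability $2^{-q}$. Conditioned on which points have rank at most $2^{-q}$, their order is uniform. By Lemma 2.1(2), the expected number of net changes at level $q$ is thus at most $2^{-q}$.

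Multiply by $2^q$, and sum over levels, nets and updates. Every point of $N^{\rm old}\oplus N^{\rm new}$ enters or leaves $N$ at some update of the batch, so this sum bounds the total weight. ∎

By Lemma 2.1(3) with $\rho=2^{-q-1}$, the following holds at any fixed time with probability $1-O(n^{-9})$.

> **(S)** For each of the three nets $N$ and each $z\in N$, there are $O(2^{\ell(z)}\log n)$ points $x$ that are within the threshold of $N$ from $z$ and satisfy $\ell(p_N(x))\le\ell(z)$.

For $\ell(z)=Q$ the bound is trivial. In particular, (S) says that $z$ is the parent of $O(2^{\ell(z)}\log n)$ points.

We analyze a batch assuming that (S) holds at both ends. Without (S), Lemmas 3.6 and 3.7 below incur an additional $O(n)$ changes and $\tilde O(nk)$ time. Each moment is an end of at most two batches, so these additional costs contribute only $O(T)$ in expectation.

**Lemma 3.6.** *In a batch, $\tilde O(\omega)$ points change their parent in $A$, $C$ or $D$. All parents can be updated in $\tilde O(k\omega)$ time.*

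*Proof.* If the parent of a surviving point changes, then its old parent has left the net or its new parent has just entered it. The first statement now follows from (S).

We store the points in lists indexed by parent. Each new point, and each point whose parent has left, finds its parent in $O(k)$ time. We then process the new net points $z$ in order of rank. For each one, we scan all points whose stored parent is later than $z$, and reassign to $z$ those within the threshold.

When $z$ is processed, every point whose correct parent is earlier than $z$ already stores that parent. So every scanned point has a correct parent of level at most $\ell(z)$. By (S), there are $O(k\,2^{\ell(z)}\log n)$ such points. ∎

An *elementary change* of a system is a point entering or leaving $C$, $D$, $K$ or $W$, or a demand changing one of its three parents. By Lemma 3.6, the plain system has $\tilde O(\omega)$ elementary changes in a batch.

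**Lemma 3.7.** *Over all batches, a refined system has $\tilde O(T)$ elementary changes in expectation. Its sets $M$, $E$, $X$, $W$ and $K$ can be maintained in $\tilde O(kT)$ expected time.*

*Proof.* Only points of level at least $q$ can have edges in the bipartite graph. A batch therefore inserts or deletes $O(\omega/2^q)$ relevant vertices. We discard the pairs that have lost an endpoint. Each new or newly unmatched vertex then searches for an unmatched neighbor, in $O(k)$ time. This restores maximality and changes $O(\omega/2^q)$ pairs.

For each point $x$ with $\ell(p_A(x))=q$, we store the number of pairs that cover $x$. We recompute this number in $O(k)$ time if $x$ is new or has changed its parent. For each changed pair, we scan all points whose parent in $A$ has level $q$, and adjust their counts and their membership in $E$. By (S), one scan takes $\tilde O(k2^q)$ time. The total is $\tilde O(k\omega)$.

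Suppose that a surviving point $x$ enters or leaves $E$, although $p_A(x)$ has not changed. Then $\ell(p_A(x))=q$, and there is a changed pair $(g,z)$ that either covers $x$ or has $z=p_A(x)$. In both cases $d(x,z)\le r$. By (S), each changed pair accounts for $\tilde O(2^q)$ such points. Together with Lemma 3.6, this shows that $E$ has $\tilde O(\omega)$ changes.

We feed these changes, deletions first, to the algorithm of Lemma 2.1(1), which maintains $X$. They depend only on the input and on the original ranks, so they are independent of the fresh ranks. Conditioned on the original ranks, each change therefore takes $\tilde O(k)$ expected amortized time and changes $O(1)$ points of $X$ in expectation. Here we use that one change to a net causes at most two changes to its first $2k+1$ points.

Every change to $W$ or $K$ comes from a change to $A$, $M$, $X$ or a parent, and each of these causes $O(1)$ of them. Summing over the batches and applying Lemma 3.5 completes the proof. ∎

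**Lemma 3.8.** *If a system has $b$ elementary changes in total, then its guards and its pool can be maintained in $\tilde O(k(b+T))$ time, with $O(b)$ deletions of moves.*

*Proof.* The sets $C$, $D$, $K$ and $W$ have size $O(k)$. For each demand we store the number of guards within $\lambda$ of it. This takes $O(k)$ time per new demand and per change to the guards. The guards change $O(b)$ times, because every entry into $C\setminus K$ is caused by an elementary change.

A demand can stop being exposed only at a promotion. A promotion of $u$ points happens only when fewer than $15u$ demands are exposed. So demands stop being exposed $O(b)$ times in total. There are at most $b$ arrivals of demands, so demands also become exposed $O(b)$ times.

At each synchronization, we delete the moves that are no longer valid, and then add moves until the pool is maximal. We account for the deletions as follows.

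- When a demand arrives, leaves, changes a parent or changes its exposure, it affects at most two candidates, and hence at most two moves. This includes the case where the common parent in a move of type (M1) disappears.
- A point that leaves $K$ affects at most one move as a removed point.
- A point that leaves $C\cup D$ affects at most one move as a reserved point.

Thus $O(b)$ moves are deleted. The final pool has at most $|C|\le b$ moves, so $O(b)$ moves are added.

It remains to find the moves. For each point of $C$, we keep the list of exposed demands whose parent it is. Call a candidate *free* if its burden has one member and no move of the pool removes it. Candidates start or stop being free, or change the demand in their burden while free, $O(b)$ times.

We group the free candidates by the parent of their demand in $A$, and separately by its parent in $D$. For each $y\in C\cup D$, we also list the free candidates whose demand is within $\lambda$ of $y$. Each change takes $\tilde O(k)$ time to record. Using these lists, we can find a move to add, or certify maximality, in $\tilde O(k)$ time. ∎

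There are $2Q+3=O(\log n)$ systems. Lemmas 3.5–3.8 therefore give Lemma 2.2(c), which completes the proof of Theorem 1.2.

## 4 A Matching Lower Bound (Theorem 1.3)

We construct a distribution over inputs that does not depend on the algorithm. All inputs have the same length, so it suffices to prove the bounds in expectation over this distribution. The algorithm knows the names of all points of $\mathcal X$, and it may query or open any of them at any time.

### 4.1 The Hard Instance

**The points:** Let $m=k-1$ and $p=\lfloor n/(2m)\rfloor$. Three kinds of points get inserted.

- A set $Z$ consisting of $m$ *rows* of $p$ points each.
- For each $s\in\{1,\dots,p\}$, a grid $Y_s$ with the same $m$ row labels and with $k-3$ *columns*. It has one point for each row and column.
- Two points $f_1,f_2$ that belong to no row.

For each $s$, choose a *hidden point* $x_s\in Z$ independently and uniformly at random. The distance between two distinct points is defined as follows.

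| Pair of points | Distance |
|---|---|
| $x_s$ and a point of $Y_s$ in the same row | $2$ |
| any other two points in the same row | $1$ |
| two points of $Z$ in different rows | $\varphi$ |
| two points in the same column of the same grid | $\varphi$ |
| all other pairs | $\varphi+1$ |

This is a metric. Two sides of a triangle sum to at least $\varphi+1$ unless both have length $1$. In that case all three points share a row, and the third side has length at most $2$.

**The updates:** First insert $Z$, and then run $p$ *phases*. Phase $s$ inserts $Y_s$, performs $k^2$ *rounds*, and deletes $Y_s$. A round inserts $f_1$ and $f_2$, and then deletes them. At all times $|V|\le n/2+k^2\le n$, and the number of updates is $T\le7pk^2$.

Each round has two checkpoints.

- The *low* checkpoint is just before $f_1$ is inserted. Here $V$ splits into $k$ cells of diameter at most $1$: the set $\{x_s\}$, and the $m$ rows of $V\setminus\{x_s\}$.
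- The *high* checkpoint is just after $f_2$ is inserted. Here $V$ splits into $k$ cells of diameter at most $\varphi$: the set $Z$, the $k-3$ columns of $Y_s$, and the sets $\{f_1\}$ and $\{f_2\}$.

**The ground space:** Embed the metric isometrically in $\ell_\infty$ by mapping each point to its vector of distances. For each of the cells above that is not a singleton, add the midpoint of its bounding box to $\mathcal X$. This point covers the cell with radius half its diameter. Hence $\mathrm{OPT}_k\le1/2$ at low checkpoints, and $\mathrm{OPT}_k\le\varphi/2$ at high checkpoints.

So far there are $n^{O(1)}$ points, and all distances are at most $\varphi+1$. Add $n^c$ *dummy* points, each at distance $\varphi+1$ from every other point, where $c$ is a sufficiently large constant. Finally, assign names to the points by a uniformly random bijection.

### 4.2 Analysis

We may assume that the algorithm makes at most $nT$ queries in expectation, since otherwise we are done. Let $\mathcal G$ be the event that it ever queries or opens a non-dummy point that has not yet been inserted.

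**Claim 4.1.** $\Pr[\mathcal G]\le1/50$.

*Proof.* With probability at least $99/100$, the algorithm makes at most $100nT$ queries, and so mentions at most $200nT+kT$ names. Until $\mathcal G$ occurs, each newly mentioned name that has not appeared in an update refers to a uniformly random point among those not yet inserted or mentioned. For large $c$, the probability that one of the first $200nT+kT$ such names is not a dummy is at most $1/100$. ∎

Call a round *cheap* if its total recourse is at most $k/100$.

**Claim 4.2.** *Suppose that $\mathcal G$ does not occur, that a round of phase $s$ is cheap, and that the output is $\alpha$-approximate at both of its checkpoints. Then the output at the low checkpoint has at most $3+k/100$ points outside $Y_s$, and one of them lies in the row of $x_s$.*

*Proof.* At the high checkpoint, the cost is at most $\alpha\varphi/2<\varphi^2=\varphi+1$. So $f_1$ and $f_2$ are centers. At most $k-2<m$ centers remain, and hence some row contains no center. Each of the $k-3$ points of $Y_s$ in that row needs a center in its own column of $Y_s$. Thus at least $k-3$ centers lie in $Y_s$. Since the round is cheap, at least $k-3-k/100$ of them are also centers at the low checkpoint.

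At the low checkpoint, the cost is at most $\alpha/2<\varphi$. The center that serves $x_s$ must therefore lie in its row and outside $Y_s$. ∎

Call a phase *fast* if the algorithm makes at most $mp/100$ queries during it.

**Lemma 4.3.** *For each round, the probability that the round is cheap and its phase is fast is at most $3/4$.*

*Proof.* Let the round belong to phase $s$. Define a *reference run*, up to the end of this phase, with the same random bits, names and updates as the real run. Its oracle treats every point that has not yet been inserted as a dummy. It also ignores the exception for $x_s$, and reports distance $1$ between $x_s$ and the points of $Y_s$ in its row. The reference run is independent of $x_s$.

Consider two events concerning the reference run.

- $\mathcal A$: one of the first $\lfloor mp/100\rfloor$ queries of phase $s$ is between $x_s$ and a point of $Y_s$. Since $x_s$ is uniform among $mp$ points, $\Pr[\mathcal A]\le1/100$.
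- $\mathcal B$: the output at the low checkpoint has at most $3+k/100$ points outside $Y_s$, and one of them lies in the row of $x_s$. Since that row is uniform, $\Pr[\mathcal B]\le(3+k/100)/(k-1)\le1/20$.

Suppose that the real phase is fast and that neither $\mathcal G$ nor $\mathcal A$ occurs. Then the two runs receive the same answers, so they agree until the end of the phase. If, in addition, the round is cheap and both of its outputs are $\alpha$-approximate, then $\mathcal B$ occurs by Claim 4.2. The probability in the lemma is therefore at most
$$\frac1{50}+\frac1{100}+\frac13+\frac13+\frac1{20}<\frac34.\qquad∎$$

Averaging Lemma 4.3 over all rounds, at least one of the following holds.

- In expectation, at least $1/8$ of the $pk^2$ rounds are not cheap. The expected total recourse is then at least $pk^3/800=\Omega(kT)$.
- In expectation, at least $1/8$ of the $p$ phases are not fast. The expected number of queries is then at least $mp^2/800=\Omega(nT/k^2)$.

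This proves Theorem 1.3. ∎

## Conclusions and Future Work

Requiring near-optimal update time and near-optimal recourse together raises the best ratio for dynamic $k$-center from $2$ to exactly $1+\sqrt5$. We leave two questions open. Can the ratio $1+\sqrt5+\epsilon$ be achieved with constant recourse? And what is the exact threshold when the optimal centers are also required to lie in $V$?

## Appendix A: State-of-the-Art for Dynamic $k$-Center

In this table $\epsilon$ is a constant, and bounds are amortized unless marked as worst-case.

| Reference | Ratio | Update time | Recourse | Adversary |
|---|---|---|---|---|
| [BEJM21, BEF+23] | $2+\epsilon$ | $\tilde O(k)$ | $O(k)$ | oblivious |
| [LHG+24, FS25] | $O(1)$ | $\mathrm{poly}(n)$ | $O(1)$ worst-case | deterministic |
| [BCG+24] | $O(\log n\log k)$ | $\tilde O(k)$ | $\tilde O(1)$ | adaptive |
| [BCF+25] | $20$ | $\tilde O(k)$ | $O(1)$ | oblivious |
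| [GS26] | $O(1)$ | $\tilde O(k)$ worst-case | $O(1)$ worst-case | adaptive |
| **Theorem 1.2** | $1+\sqrt5+\epsilon$ | $\tilde O(k)$ | $\tilde O(1)$ | oblivious |
| **Theorem 1.3 (impossible)** | $<1+\sqrt5$ | $o(n/k^2)$ | $o(k)$ | oblivious |
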